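\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,cite}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Halver}{\textsf{Halver}}
\newcommand{\Shovel}{\textsf{Shovel}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Two-finger Sort: Deterministic Data-Oblivious Sorting\\
on a Tape in $O(n\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present \emph{Two-finger Sort}, a deterministic data-oblivious algorithm
that sorts $n$ items in $O(n\log n)$ time on a tape, where every move of a head
to a neighboring cell costs one step. It works in place with two heads, and
both its running time and its number of heads are optimal for comparison
sorting. To our knowledge, the best previous deterministic bound was the
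$O(n\log^2 n)$ achieved by Batcher's networks of 1968. It follows that an
oblivious multitape Turing machine can sort asymptotically as fast as merge
sort. A variant of the algorithm uses a constant number of heads, each changing
direction only $O(\log n)$ times. We take from Goodrich's Zig-zag Sort the idea
of shoveling misplaced items between neighboring subarrays, and we implement it
with \emph{monotone expanders}. Along the way, we give an explicit
constant-degree monotone expander with a short, elementary proof. The earlier
constructions we know of either have unbounded degree or rely on deep results
about expansion in $\mathrm{SL}_2(\mathbb{R})$.
\end{abstract}

\section{Introduction}
A \emph{tape} is an array that can be accessed only through a constant number
of \emph{heads}, each of which takes one step to move to an adjacent cell. A
deterministic tape algorithm is \emph{data-oblivious} if the motion of its
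heads is determined by the size of the input alone. Neither restriction, taken
by itself, makes sorting more expensive. Merge sort runs on tapes in
$O(n\log n)$ time (e.g., see~\cite{knuth}), but its heads advance according to
the outcomes of comparisons. The AKS network~\cite{aks} and Goodrich's Zig-zag
Sort~\cite{zigzag} are data-oblivious and make $O(n\log n)$ comparisons, but
they jump through memory along the edges of expander graphs.

The classic ways of meeting both restrictions lose a logarithmic factor.
Batcher's networks~\cite{batcher} can be run as $O(\log^2 n)$ sequential
passes. The oblivious simulation of Pippenger and Fischer~\cite{pf} turns $T$
steps of a Turing machine into $O(T\log T)$ steps, so it does no better when
applied to merge sort. Shellsort networks are also sequential, with two heads a
fixed distance apart in each pass, but they need
$\Omega(n\log^2 n/(\log\log n)^2)$ comparators~\cite{ps}. The recent
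$O(n\log n)$ bound for Shellsort of Du and Wan~\cite{dw26} concerns the average
case of the ordinary, data-dependent algorithm.

The same tension appears in privacy-preserving storage, where access patterns
must be hidden and seeks are expensive. Asharov
\textit{et al.}~\cite{local} study oblivious RAM simulations that preserve
locality, and they rely on bitonic sort for this purpose. Their bucket
oblivious sort~\cite{bucket} runs in $O(n\log n)$ time, but it is randomized,
may fail, and needs a private buffer of non-constant size for this bound. There
are also data-oblivious sorting algorithms for external memory (e.g.,
see~\cite{g11,rs}), but that model grants random access to blocks. Thus, it has
remained open whether deterministic data-oblivious sorting on tapes is possible
in $O(n\log n)$ time.

We show that it is. Our algorithm, \emph{Two-finger Sort}, is a sorting network
whose comparators can be visited in order by two heads that travel a total
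distance of $O(n\log n)$ (Theorem~\ref{thm:main}). It yields an oblivious
multitape Turing machine that sorts $n$ records of $w$ bits in $O(nw\log n)$
steps (Theorem~\ref{thm:tm}). With a constant number of heads on one tape, it
can also be arranged so that each head reverses only $O(\log n)$ times
(Theorem~\ref{thm:rev}).

The starting point is the central idea of Zig-zag Sort~\cite{zigzag}: items
that are far out of place need no long-range comparisons. A linear-size
\emph{attenuator}, applied to each pair of neighboring subarrays in turn,
shovels them along while leaving only a small fraction behind. This already
suits a tape, except for the expanders inside the attenuator. We use expanders
that are unions of a constant number of order-preserving matchings, since two
heads can follow such a matching in a single pass.

These graphs, called \emph{monotone expanders}, have proved hard to obtain.
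Dvir and Shpilka~\cite{ds} achieved logarithmic degree, and Dvir and
Wigderson~\cite{dw} gave an elementary construction whose degree is an iterated
logarithm. Constant degree was reached by Bourgain~\cite{b09} and Bourgain and
Yehudayoff~\cite{by} through a difficult analysis of expansion in
$\mathrm{SL}_2(\mathbb{R})$ (see also~\cite{bis}). Their graphs would suffice
for Theorem~\ref{thm:main}. We instead give a new construction
(Theorem~\ref{thm:exp}), which a Turing machine can easily tabulate and whose
proof uses only basic Fourier analysis. As far as we know, it is the first
elementary construction of constant degree. Its proof is in an appendix, and
with it the paper is self-contained, apart from the 0-1 principle.

\section{The Two-finger Sort Algorithm}
A \emph{compare-exchange} of cells $i<j$ puts the smaller of their items in
cell $i$ and the larger in cell $j$. The \emph{travel} of a sequence of
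compare-exchanges, $(i_1,j_1),(i_2,j_2),\ldots$, is
\[
\sum_\tau \bigl(|i_{\tau+1}-i_\tau|+|j_{\tau+1}-j_\tau|\bigr),
\]
which is the number of moves two heads make to perform it.

We use two kinds of procedures. Each is a fixed sequence of compare-exchanges
on two adjacent subarrays of equal size, and each is specified by its effect on
inputs of 0's and 1's. The first is due to Ajtai, Koml\'os, and
Szemer\'edi~\cite{aks}.
\begin{itemize}
\item An \emph{$\epsilon$-halver} acts on subarrays $(X,Y)$ of size $t$ each.
If they hold $k\le t$ 1's, then at most $\epsilon k$ of these end in $X$. If
they hold $k\le t$ 0's, then at most $\epsilon k$ of these end in $Y$.
\end{itemize}
The second combines Goodrich's attenuator with his inner zig-zag
step~\cite{zigzag}.
\begin{itemize}
\item A \emph{$\delta$-shovel} acts on subarrays $(A,B)$ of size $s$ each.
Suppose they start with $a$ and $b$ 1's, respectively, and $A$ ends with $a'$
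1's. We require the following.
\begin{enumerate}
\item[(S1)] $a'\le a$ and $a'\le\max\{0,a+b-s\}+\delta s$.
\item[(S2)] If $a+b\le 2s/3$, then $a'\le\delta b$.
\item[(S3)] If there are at most $2s/3$ 0's in all, then the number that end in
$B$ is at most $\delta$ times the number that start in $A$.
\end{enumerate}
\end{itemize}
Note that the bound in (S2) does not depend on $a$. In a left-to-right sweep,
$A$ holds the load collected so far, and what is dropped is proportional only
to what is newly picked up.

Figure~\ref{fig:main} gives the algorithm. Its three inner loops are those of
Zig-zag Sort.

\begin{figure}[hbt]
\textbf{Algorithm} \textsf{TwoFingerSort}$(A)$
\begin{algorithmic}[1]
\FOR{$s\leftarrow n/2,\,n/4,\ldots,1$}
\STATE View $A$ as consecutive subarrays, $A_1,\ldots,A_N$, of size $s$, where $N=n/s$
\FOR[split]{$i\leftarrow 1,3,\ldots,N-1$}
\STATE \Shovel$(A_i,A_{i+1})$
\ENDFOR
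\FOR[zig]{$i\leftarrow 1$ to $N-1$}
\STATE \Shovel$(A_i,A_{i+1})$
\ENDFOR
\FOR[zag]{$i\leftarrow N-1$ downto $1$}
\STATE \Shovel$(A_i,A_{i+1})$
\ENDFOR
\ENDFOR
\end{algorithmic}
\caption{\label{fig:main}\textbf{Two-finger Sort}, for $n$ a power of 2. The
procedure \Shovel\ is a $\delta$-shovel with $\delta=1/32$. We call each
iteration of the outer loop a \emph{phase}.}
\end{figure}

\section{Expanders, Halvers, and Shovels}
\label{sec:parts}
Let $t$ be a power of 2, and write $[t]=\{0,\ldots,t-1\}$. A \emph{monotone
map} is a strictly increasing function from a subset of $[t]$ into $[t]$.
Inverses and compositions of monotone maps are monotone maps. In this section,
we define a family, $\F_t$, of such maps, and we build \Halver\ and \Shovel\
from it.

\subsection{The Monotone Expander}
Cut the $\log_2 t$ bits of an index $x\in[t]$, starting at the most significant
end, into \emph{segments} $1,\ldots,R$. Segment $r$ has $256(r+9)$ bits, except
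that the last one may be shorter. If $R\le2$, then $t$ is bounded, and we let
$\F_t$ consist of all shifts $x\mapsto x+h$ with $|h|<t$.

Suppose $R\ge3$. We group the segments in two ways, called \emph{layouts}. For
layout $f\in\{1,2\}$, let $m=\lfloor(R-f)/2\rfloor$ and write $x$ as a tuple of
binary numbers, $(y_0,y_1,\ldots,y_m,z)$, as follows.
\begin{itemize}
\item The coordinate $y_0$ consists of segments $1,\ldots,f$, which we call
\emph{active}.
\item For $1\le j\le m$, the coordinate $y_j$ consists of segment $f+2j-1$, its
\emph{guard}, followed by segment $f+2j$, which is \emph{active}.
\item The coordinate $z$ is segment $R$ if that segment is left over, and is
$0$ otherwise.
\end{itemize}
Odd segments are active in layout 1, and even segments are active in layout 2.
Let $M_j$ be the number of values of $y_j$. For $j\ge1$, let $u_j=f+2j+9$, and
let $a_j$ be the length of the active segment of $y_j$. Then $a_j\le256u_j$,
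with equality for $j<m$, and $M_j=2^{a_j+256(u_j-1)}$.

Let $\Omega$ be the set of tuples obtained by allowing $y_1,\ldots,y_m$ to be
arbitrary integers, ordered lexicographically. We identify $[t]$ with the box
$Q\subseteq\Omega$ in which $0\le y_j<M_j$ for all $j$; this respects order.
For $1\le j\le m$, divide the low-order bits of $y_{j-1}$ into 64
\emph{fields},
\[
F_{j,i}=\lfloor y_{j-1}/4^{iu_j}\rfloor \bmod 4^{u_j},\qquad 0\le i<64.
\]
The \emph{generators} of a layout are the following bijections of $\Omega$.
\begin{itemize}
\item A \emph{rotation} adds a constant to $y_0$ modulo $M_0$.
\item For $\nu\in\{0,1\}$, $0\le\sigma\le256$, and $0\le i<64$, the
\emph{shear} $U_{\nu,\sigma,i}$ adds $2^{\sigma u_j}F_{j,i}$ to $y_j$, for
every $1\le j\le m$ such that $j\equiv\nu\pmod 2$ and $\sigma u_j<a_j+u_j$.
\end{itemize}
A shear is a bijection because it does not change the coordinates that it
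reads. It preserves lexicographic order because the amount added to $y_j$
depends only on $y_{j-1}$.

A shear adds less than $2^{a_j+3u_j}$ to $y_j$. Hence, it maps $Q$ into the
larger box $Q^+$ given by $0\le y_j<M_j+2^{a_j+3u_j}$ for $1\le j\le m$. Since
the $u_j$ are distinct integers, each at least 12, the \emph{margin},
$W=Q^+\setminus Q$, satisfies
\[
\frac{|W|}{t}=\prod_{j=1}^m\bigl(1+2^{3u_j-256(u_j-1)}\bigr)-1\le 2^{-30}.
\]
The family $\F_t$ consists of the following maps, for both layouts, together
with their inverses:
\begin{enumerate}
\item the (at most two) monotone pieces of each rotation of $Q$, including the
identity;
\item for each shear $U$, its restriction to those $x\in Q$ with $U(x)\in Q$;
\item for each shear $U$ and each $h\in[2^{30}]$, the \emph{spill map},
\[
x\mapsto h|W|+\mathrm{rank}_W(U(x)),
\]
defined on those $x\in Q$ with $U(x)\in W$. Here $\mathrm{rank}_W(y)$ is the
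number of points of $W$ that precede $y$.
\end{enumerate}
These are all monotone maps on $[t]$. Since $M_0$ is bounded, $|\F_t|$ is at
most an absolute constant, $d$.

\subsection{The \Halver\ and \Shovel\ Procedures}
Let $X$ and $Y$ be subarrays of size $t$, and let $g$ be a monotone map. A
\emph{pass along $g$} compare-exchanges $X[x]$ with $Y[g(x)]$, for each $x$ in
the domain of $g$, in increasing order. Both heads move only to the right
during a pass. The two procedures are given in Figure~\ref{fig:shovel}.

\begin{figure}[hbt]
\textbf{Algorithm} $\Halver_\epsilon(X,Y)$, where $|X|=|Y|=t$:
\begin{algorithmic}[1]
\STATE Let $r$ be the least integer with $(1+\gamma)^r\ge1/\epsilon$, where $\gamma=2^{-29}$
\FOR{each sequence, $g_1,\ldots,g_{2r}$, of maps in $\F_t$}
\STATE Make a pass along $g_{2r}\circ\cdots\circ g_1$
\ENDFOR
\end{algorithmic}
\medskip
\textbf{Algorithm} \Shovel$(A,B)$, where $|A|=|B|=s$:
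\begin{algorithmic}[1]
\STATE Compare-exchange $A[x]$ with $B[x]$, for each $x\in[s]$
\STATE $X\leftarrow A$; \ $Y\leftarrow B$
\FOR[round $l$]{$l\leftarrow1,2,\ldots$}
\STATE $\Halver_{\epsilon_l}(X,Y)$, where $\epsilon_l=\delta/(l(l+1))$
\IF{$|X|=1$}
\STATE \textbf{return}
\ENDIF
\STATE Let $X',X''$ be the left and right halves of $X$, and $Y',Y''$ those of $Y$
\STATE $\Halver_{\epsilon_l}(X',X'')$; \ $\Halver_{\epsilon_l}(Y',Y'')$
\STATE $X\leftarrow X''$; \ $Y\leftarrow Y'$
\ENDFOR
\end{algorithmic}
\caption{\label{fig:shovel}\textbf{The \Halver\ and \Shovel\ algorithms.} The
names $X$ and $Y$ refer to windows of the array; no items are copied.}
\end{figure}

The nested windows in \Shovel\ come from Goodrich's \textsf{Attenuate}
procedure, and line~1 is the compare-exchange form of his inner zig-zag
step~\cite{zigzag}. Where he controls the error with a second recursive call,
we use stronger halvers as the windows shrink. A window is then never revisited
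once it has been left, which will matter in Theorem~\ref{thm:rev}.

\section{An Analysis of Two-finger Sort}
By the 0-1 principle (e.g., see~\cite{knuth}), a fixed sequence of
compare-exchanges and swaps that sorts every input of 0's and 1's sorts every
input. We therefore consider only such inputs.

\subsection{Establishing the Correctness of the \Halver\ Method}
For $S\subseteq[t]$, let $\Gamma(S)$ be the union of the images of $S$ under
the maps in $\F_t$. Then $S\subseteq\Gamma(S)$, and the relation
$x'\in\Gamma(\{x\})$ is symmetric.

\begin{theorem}
\label{thm:exp}
For every power of two, $t$, the family $\F_t$ of at most $d$ monotone maps
satisfies $|\Gamma(S)|\ge(1+\gamma)|S|$ whenever $|S|\le t/2$, where
$\gamma=2^{-29}$.
\end{theorem}

We prove this in the appendix; here is the idea. Classify each Fourier
character of $\Omega$ by the first coordinate in which it oscillates quickly.
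If this coordinate is $y_j$, then suitable shears make the character oscillate
quickly in $y_{j-1}$, in 64 nearly orthogonal ways. So a set that is nearly
invariant under the generators has little Fourier weight on such characters,
and it hardly depends on the active segments. The guards absorb carries, which
keeps the margin small, and the segments that serve as guards in one layout are
active in the other.

\begin{lemma}[Halver Lemma]
\label{lem:halver}
For $0<\epsilon\le1/2$, the procedure $\Halver_\epsilon$ is an
$\epsilon$-halver. It makes $O(\epsilon^{-\kappa})$ passes, for an absolute
constant $\kappa$.
\end{lemma}
\begin{proof}
There are at most $d^{2r}$ passes, and $r=O(\log(1/\epsilon))$. The rest is the
standard argument from~\cite{aks}. By Theorem~\ref{thm:exp}, for any set $S$,
\begin{equation}
\label{eq:grow}
|\Gamma^r(S)|\le t/2\quad\Longrightarrow\quad|\Gamma^r(S)|\ge|S|/\epsilon .
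\end{equation}
Suppose there are $k\le t$ 1's, and let $S$ be the set of positions in $X$ that
end with a 1. Entries of $X$ never increase and entries of $Y$ never decrease,
so every position of $Y$ in $\Gamma^{2r}(S)$ ends with a 1. Thus,
$|S|+|\Gamma^{2r}(S)|\le k$.

Suppose $|S|>\epsilon k$. Since $|\Gamma^r(S)|\le k$, (\ref{eq:grow}) forces
$|\Gamma^r(S)|>t/2$. The set $S'=[t]\setminus\Gamma^{2r}(S)$ has size at least
$t-k+|S|>\epsilon t$, so (\ref{eq:grow}) also forces $|\Gamma^r(S')|>t/2$. But
$\Gamma^r(S)$ and $\Gamma^r(S')$ are disjoint, by symmetry of $\Gamma$, which
is a contradiction. The bound for 0's follows in the same way.
\end{proof}

\subsection{Establishing the Correctness of the \Shovel\ Method}
\begin{lemma}[Shovel Lemma]
\label{lem:shovel}
For $\delta=1/32$, the procedure \Shovel\ is a $\delta$-shovel. It makes $O(s)$
compare-exchanges and has travel $O(s)$.
\end{lemma}
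\begin{proof}
Round $l$ takes place within distance $t=s/2^{l-1}$ of the boundary between $A$
and $B$, and it makes $O(l^{2\kappa})$ passes. Its size and travel, including
the repositioning of the heads, are therefore $O(l^{2\kappa}s/2^l)$. These
bounds sum to $O(s)$.

For (S1), no compare-exchange moves a 1 from $B$ to $A$, so $a'\le a$, and it
is enough to check the second inequality after the first halver. If
$a+b\le s$, that halver leaves at most $\delta s$ 1's in $A$. Otherwise, it
leaves at most $\delta s$ 0's in $B$, and hence at most $a+b-s+\delta s$ 1's in
$A$. (This is essentially the Overflow Lemma of~\cite{zigzag}.)

For (S2), suppose $a+b\le2s/3$. After line~1, a cell $A[x]$ holds a 1 only if
$B[x]$ started with one. So $A$ holds at most $b$ 1's from then on.

\textbf{Claim:} \textit{If a round starts with $|X|=|Y|=t$, then $X\cup Y$
holds at most $2t/3$ 1's.}

This is true of round 1. Assume it for round $l$, where $t\ge2$, and write
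$\epsilon=\epsilon_l\le1/64$. After line~4, $X$ holds at most $\epsilon t$ 1's,
and $Y$ holds at least $t/3$ 0's. If $Y$ holds at most $t/2$ 0's, then line~8
puts at least $(1-\epsilon)t/3$ of them in $Y'$. If it holds more, then line~8
leaves at most $\epsilon t/2$ 1's in $Y'$. In both cases, $Y'$ ends with at
most $t/6+\epsilon t/2$ 1's. Thus, the number of 1's in $X''\cup Y'$ is at most
\[
t/6+3\epsilon t/2\le (2/3)(t/2),
\]
which proves the claim.

When line~8 is reached in round $l$, the number of 1's in $X$ is at most
$\epsilon_l t\le t/2$, and it is also at most $b$. So at most $\epsilon_l b$ of
them are left in $X'$, which is not touched again. In the last round, $t=1$,
and the claim shows that $X$ holds no 1. Therefore,
$a'\le\sum_l\epsilon_l b\le\delta b$.

Property (S3) follows by exchanging left with right and 0 with 1.
\end{proof}

\subsection{The Correctness of the Main Two-finger Sort Algorithm}
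Because $\delta$ is small, a single invariant can take the place of the family
of potential functions in~\cite{zigzag}. Suppose the input has $K$ 0's. During
the phase with subarray size $s$, let $p_i$ be the current number of 1's in
$A_1,\ldots,A_i$, for $0\le i\le N$. In the sorted array, this number is
$p_i^*=\max\{0,is-K\}$. Define the \emph{dirtiness} of boundary $i$ to be
\[
D_i=p_i-p_i^*\ge0.
\]
Then $D_0=D_N=0$, and the number of 0's to the right of boundary $i$ is
$D_i+\max\{0,K-is\}$.

A call \Shovel$(A_i,A_{i+1})$ changes no dirtiness other than $D_i$, and it
does not increase $D_i$. By (S1), it leaves
$p_i\le\max\{p_{i-1},\,p_{i+1}-s\}+\delta s$. Since $p^*_{i-1}\le p_i^*$ and
$p^*_{i+1}-s\le p_i^*$, just after the call we have
\begin{equation}
\label{eq:local}
D_i\le\max\{D_{i-1},D_{i+1}\}+\delta s .
\end{equation}

\begin{lemma}[Clean Boundary Lemma]
\label{lem:clean}
At the end of the phase with subarray size $s$, we have $D_i\le2\delta s$ for
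all $i$.
\end{lemma}
\begin{proof}
We use induction on the phases. When a phase begins, its even boundaries are
the boundaries of the previous phase, so they have dirtiness at most
$4\delta s$. (In the first phase, they are the two ends of the array.) By
(\ref{eq:local}), after the split loop every boundary has dirtiness at most
$5\delta s<s/6$.

Choose $c\in\{0,\ldots,N\}$ with $|cs-K|\le s/2$. For the rest of the phase,
there are at most $s/2+s/6=2s/3$ 1's to the left of boundary $c$, and at most
$2s/3$ 0's to its right.

Consider the zig loop, and let $b_i$ be the number of 1's in $A_i$ when it
begins. For $i<c$, the pair $(A_i,A_{i+1})$ lies to the left of boundary $c$,
and $A_{i+1}$ is untouched until this pair is reached. By (S2), the call on
this pair leaves at most $\delta b_{i+1}$ 1's in $A_i$, and the loop does not
return to $A_i$. So, after the zig loop,
\[
D_i\le p_i\le\delta(b_2+\cdots+b_c)\le\delta s\qquad\text{for all } i<c.
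\]
These bounds persist, because dirtiness never increases.

The same argument, with (S3), applies to the calls with $i>c$ in the zag loop.
After these calls, at most $\delta s$ 0's lie to the right of any boundary
$i>c$, so $D_i\le\delta s$ for all $i>c$. If $c$ is $0$ or $N$, then $D_c=0$.
Otherwise, the next call is the one at boundary $c$, and (\ref{eq:local}) gives
$D_c\le2\delta s$.
\end{proof}

\begin{theorem}
\label{thm:main}
For every $n$, there is a sorting network on $n$ inputs with size $O(n\log n)$
and travel $O(n\log n)$. That is, two heads on one tape can sort $n$ items in
place, deterministically and data-obliviously, in $O(n\log n)$ time.
\end{theorem}
\begin{proof}
Suppose first that $n$ is a power of 2. After the phase with $s=1$,
Lemma~\ref{lem:clean} gives $D_i\le1/16$ for all $i$. Hence, every $D_i$ is
$0$, and the array is sorted. Each phase makes $O(n/s)$ calls to \Shovel, each
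costing $O(s)$ by Lemma~\ref{lem:shovel}. The heads move $O(s)$ cells between
consecutive calls in a loop, and $O(n)$ cells between loops. So each of the
$\log_2 n$ phases costs $O(n)$.

For other $n$, append copies of $+\infty$ to reach a power of 2. These never
move, so we may delete all the comparators that touch them. By the triangle
inequality, this does not increase the travel.
\end{proof}

\section{Turing Machines and Head Reversals}
Theorem~\ref{thm:main} does not charge for deciding where the heads go next.
The following theorem does.

\begin{theorem}
\label{thm:tm}
There is a deterministic multitape Turing machine that sorts any $n\ge2$
records of $w\ge1$ bits each in $O(nw\log n)$ steps, and whose head positions
at each step depend only on $n$ and $w$. Only two of its tapes hold records.
\end{theorem}
\begin{proof}
Pad the input with maximal records, so that $n$ is a power of 2. Represent a
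monotone map on $[t]$ by two $t$-bit strings, which mark its domain and its
range. We can compute $g'\circ g$ in $O(t)$ steps: scan the range of $g$
alongside the domain of $g'$, record in order which marked positions of each
are common to both, and use these records to filter the domain of $g$ and the
range of $g'$.

The machine first tabulates $\F_t$ for $t=1,2,4,\ldots,n/2$. With the segments
and fields marked on a work tape, a shear $U$ can be applied to one tuple in
$O(\log t)$ steps, by copying and adding bit strings. We enumerate $U(Q)$ and
$Q^+$ together in lexicographic order. This takes $O(t\log t)$ steps, since
$|Q^+|\le2t$, and it yields the strings for the restriction of $U$ and for its
spill maps. Rotations and inverses are immediate. The total time is
$O(n\log n)$. We store the tables by increasing $t$, so that the table for $t$
lies within $O(t)$ cells of the start of its tape.

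The machine then runs Two-finger Sort, keeping $s$, $t$, and $w$ in unary. To
make a pass on adjacent windows $(X,Y)$ of size $t$, it computes the required
composition, copies $Y$ to a second tape, scans the two windows as the two
strings direct, and copies $Y$ back. Each compare-exchange takes $O(w)$ steps:
one scan of the two records compares them, and a second scan rewrites both,
whether or not they are exchanged. Including all bookkeeping, round $l$ of
\Shovel\ takes $O(l^{O(1)}ws/2^l)$ steps. So a call takes $O(ws)$ steps and a
phase takes $O(wn)$ steps. No head movement depends on the contents of a
record.
\end{proof}

In addition, the heads need not turn around often if we allow more of them,
along with unconditional swaps and comparators of either orientation.

\begin{theorem}
\label{thm:rev}
If $n$ is a power of $2$, then a constant number of heads on one tape can sort
$n$ items in place, deterministically and data-obliviously, in $O(n\log n)$
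time, with each head changing direction $O(\log n)$ times.
\end{theorem}
\begin{proof}
Define the \emph{width} of a list of addresses to be the least number of
nondecreasing sublists into which it can be split. If the addresses used by a
sequence of operations have width $H$, then $2H$ heads moving only to the right
can perform it, with $H$ serving first operands and $H$ serving second
operands. Width is subadditive under concatenation and interleaving. Moreover,
by chaining the odd lists and the even lists separately, we have the following:
\begin{itemize}
\item[($*$)] If $L_1,L_2,\ldots$ each have width at most $H$, and each
$L_{i+2}$ lies entirely to the right of $L_i$, then their concatenation has
width at most $2H$.
\end{itemize}

We change \Shovel\ in two ways. First, we reverse the halver inside $Y$, so
that small items go to its right half, and we keep that half as the new $Y$.
Second, after every pass in a round $l\ge2$, we swap the contents of $X$ with
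the next aligned window of the same size in $A$, wrapping around at the end of
$A$, and we let $X$ denote this new window. We do the same for $Y$ in $B$.
These swaps preserve the contents of $X$ and $Y$, and they move no item between
$A$ and $B$. So the proof of (S1)--(S3) is unchanged, and the cost is still
$O(s)$.

Round 1 has $O(1)$ passes, and hence width $O(1)$. In the later rounds, call a
pass together with the swaps after it a \emph{step}. The addresses that a step
uses in $A$ have width at most 4, and they lie in two consecutive windows. The
window $X$ advances by $\sum_l O(l^{2\kappa}s/2^l)=O(s)$ cells in all, so it
wraps around $O(1)$ times. Between wrap-arounds, the steps satisfy the
hypothesis of ($*$), since shrinking $X$ keeps its right half. The same holds
in $B$. Thus, the modified \Shovel\ has width $O(1)$.

By ($*$) again, the split and zig loops have width $O(1)$. In the zag loop, we
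use the mirror image of the modified \Shovel, with the order on items also
reversed. This is again a $\delta$-shovel, and it needs only left-moving heads.
Each head therefore crosses the tape $O(1)$ times in each phase.
\end{proof}

\section{Some Remarks on Optimality and Constant Factors}
The time bound in Theorem~\ref{thm:main} is optimal, since sorting needs
$\log_2 n!$ comparisons. So is the number of heads. Reversing an array requires
a total displacement of $\Omega(n^2)$, so a single head that carries $O(1)$
items needs $\Omega(n^2)$ moves.

The number of reversals in Theorem~\ref{thm:rev} is also optimal. Between two
moves, $H$ heads can rearrange the items they scan in at most $H!$ ways. Thus,
for constant $H$, undoing all $n!$ permutations takes $\Omega(n\log n)$ moves,
and so $\Omega(\log n)$ reversals on a tape of length $n$. We make no claim
about reversals when each tape has only one head. Nor do we claim a lower bound
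for Turing machines that may compute freely with the bits of their records.

Our constant factors are astronomically large, far larger than those of Zig-zag
Sort with ordinary expanders. They come almost entirely from the degree and
expansion of $\F_t$ and from the powering in Lemma~\ref{lem:halver}. We chose
these parameters to keep the proofs short, and Batcher's networks remain the
better choice for inputs of any realistic size.

\section{Conclusion}
Deterministic comparison sorting can be data-oblivious and sequential at the
same time, with no asymptotic loss. The shoveling of Zig-zag Sort confines the
work to neighboring subarrays, and monotone expanders let two heads carry it
out. Through the reductions in~\cite{ds,dw}, Theorem~\ref{thm:exp} also gives
elementary constructions of constant-degree dimension expanders over every
field and of expanders with bounded page number. It would be interesting to
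find monotone halvers of degree small enough for practical use.

{\small
\begin{thebibliography}{99}
\bibitem{aks} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Sorting in $c\log n$
parallel steps. \textit{Combinatorica}, 3:1--19, 1983.
\bibitem{local} G.~Asharov, T.-H.~H. Chan, K.~Nayak, R.~Pass, L.~Ren, and
E.~Shi. Locality-preserving oblivious RAM. In \textit{EUROCRYPT}, 2019.
\bibitem{bucket} G.~Asharov, T.-H.~H. Chan, K.~Nayak, R.~Pass, L.~Ren, and
E.~Shi. Bucket oblivious sort: An extremely simple oblivious sort. In
\textit{SOSA}, 2020.
\bibitem{batcher} K.~E. Batcher. Sorting networks and their applications. In
\textit{AFIPS Spring Joint Computer Conference}, pages 307--314, 1968.
\bibitem{b09} J.~Bourgain. Expanders and dimensional expansion.
\textit{C. R. Math. Acad. Sci. Paris}, 347, 2009.
\bibitem{by} J.~Bourgain and A.~Yehudayoff. Expansion in
$\mathrm{SL}_2(\mathbb{R})$ and monotone expanders.
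\textit{Geom. Funct. Anal.}, 23:1--41, 2013.
\bibitem{bis} R.~Boutonnet, A.~Ioana, and A.~Salehi Golsefidy. Local spectral
gap in simple Lie groups and applications. \textit{Invent. Math.}, 208, 2017.
\bibitem{burger} M.~Burger. Kazhdan constants for $\mathrm{SL}(3,\Z)$.
\textit{J. Reine Angew. Math.}, 413, 1991.
\bibitem{dw26} C.~Du and Z.~Wan. Shellsort with $O(n\log n)$ average-case
complexity. arXiv:2611.27671, 2026.
\bibitem{ds} Z.~Dvir and A.~Shpilka. Towards dimension expanders over finite
fields. \textit{Combinatorica}, 31, 2011.
\bibitem{dw} Z.~Dvir and A.~Wigderson. Monotone expanders: Constructions and
applications. \textit{Theory of Computing}, 6, 2010.
\bibitem{gg} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized
superconcentrators. \textit{J. Comput. Syst. Sci.}, 22, 1981.
\bibitem{g11} M.~T. Goodrich. Data-oblivious external-memory algorithms for the
compaction, selection, and sorting of outsourced data. In \textit{SPAA}, 2011.
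arXiv:1103.5102.
\bibitem{zigzag} M.~T. Goodrich. Zig-zag Sort: A simple deterministic
data-oblivious sorting algorithm running in $O(n\log n)$ time. In
\textit{STOC}, 2014. arXiv:1403.2777.
\bibitem{knuth} D.~E. Knuth. \textit{The Art of Computer Programming, Volume 3:
Sorting and Searching}. Addison-Wesley, 2nd edition, 1998.
\bibitem{margulis} G.~A. Margulis. Explicit constructions of concentrators.
\textit{Problemy Peredachi Informatsii}, 9(4), 1973.
\bibitem{pf} N.~Pippenger and M.~J. Fischer. Relations among complexity
measures. \textit{J. ACM}, 26:361--381, 1979.
\bibitem{ps} C.~G. Plaxton and T.~Suel. Lower bounds for Shellsort.
\textit{J. Algorithms}, 23, 1997.
\bibitem{rs} V.~Ramachandran and E.~Shi. Data oblivious algorithms for
multicores. In \textit{SPAA}, 2021. arXiv:2008.00332.
\bibitem{shalom} Y.~Shalom. Bounded generation and Kazhdan's property (T).
\textit{Publ. Math. IH\'ES}, 90, 1999.
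\end{thebibliography}
}

\appendix
\section{The Proof of Theorem~\ref{thm:exp}, Establishing the Expansion of $\F_t$}
The use of shears and Fourier analysis to prove expansion goes back to
Margulis~\cite{margulis} and Gabber and Galil~\cite{gg}. Our partition of the
characters is modeled on the arguments of Burger~\cite{burger} and
Shalom~\cite{shalom} for relative property~(T). That shifts controlled by more
significant digits preserve lexicographic order is the observation behind the
product of Dvir and Wigderson~\cite{dw}. The guards, the two layouts, and the
spill maps are what let us combine these ideas at constant degree.

If $R\le2$, then $\Gamma(S)=[t]$ for every nonempty $S$, and we are done. So
assume $R\ge3$, and fix a layout for now. We work in $\ell^2(\Omega)$, where a
generator $U$ acts unitarily by $U\phi=\phi\circ U^{-1}$. Write
$e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$, and let $|\theta|_{\mathbb T}$ be the
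distance from $\theta$ to the nearest integer.

Take the Fourier transform in $y_0\in\Z/M_0\Z$ and in $y_1,\ldots,y_m\in\Z$.
The frequencies are $\theta_0\in(M_0^{-1}\Z)/\Z$ and
$\theta_1,\ldots,\theta_m\in\mathbb{R}/\Z$. Put
\[
q_0=M_0\qquad\text{and}\qquad q_j=2^{a_j+u_j}\quad(1\le j\le m).
\]
Call index $j$ \emph{slow} if $|\theta_j|_{\mathbb T}<1/(2q_j)$, and
\emph{fast} otherwise. In particular, index $0$ is slow exactly when
$\theta_0=0$. We split the identity into four orthogonal projections,
\[
I=P_{\rm top}+P_0+P_1+P_{\rm slow}.
\]
Here $P_{\rm top}$ keeps the frequencies for which index $0$ is fast. For
$\nu\in\{0,1\}$, the projection $P_\nu$ keeps those whose least fast index is
positive and has parity $\nu$. Finally, $P_{\rm slow}$ keeps those with no fast
index.

\begin{lemma}[Equal Mass Lemma]
\label{lem:mass}
Suppose the Fourier transform of $\psi\in\ell^2(\Z)$ is supported on
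$|\theta|_{\mathbb T}<1/(2q)$. Then the sum of $|\psi(y)|^2$ over a residue
class modulo $q$ is the same for all $q$ classes.
\end{lemma}
\begin{proof}
For $0<h<q$, the functions $\psi(y)$ and $e(hy/q)\psi(y)$ have disjoint Fourier
supports, so they are orthogonal. That is, $\sum_y|\psi(y)|^2e(hy/q)=0$. Thus,
the vector of class sums has no nonconstant Fourier component.
\end{proof}

The same conclusion holds trivially for a constant function on $\Z/M_0\Z$, with
$q=q_0$. Next, define the contractions
\[
T_{\nu,\sigma}=\frac1{64}\sum_{i=0}^{63}U_{\nu,\sigma,i}
\qquad\text{and}\qquad
T_\nu=\prod_{\sigma=0}^{256}T_{\nu,\sigma}.
\]

\begin{lemma}[Fast Frequency Lemma]
\label{lem:fast}
For $\nu\in\{0,1\}$, we have $\|P_\nu T_\nu\|\le1/7$.
\end{lemma}
\begin{proof}
We bound the adjoint, $T_\nu^*P_\nu$. Let $J$ be the set of indices
$1\le j\le m$ of parity $\nu$, and take the Fourier transform only in the
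coordinates in $J$. Both $P_\nu$ and the shears $U_{\nu,\sigma,i}$ commute with
translations in these coordinates. So it suffices to prove the bound for each
fixed value of $(\theta_j)_{j\in J}$, on functions of the remaining
coordinates. On such functions, $U_{\nu,\sigma,i}^*$ is multiplication by
\begin{equation}
\label{eq:mult}
\prod_{j\in J:\ \sigma u_j<a_j+u_j}e\bigl(2^{\sigma u_j}\theta_jF_{j,i}\bigr).
\end{equation}
Hence, each $T_{\nu,\sigma}^*$ is multiplication by a function of modulus at
most 1, and it is enough to find one $\sigma$ with
$\|T_{\nu,\sigma}^*P_\nu\|\le1/7$ for the fixed frequencies.

If no index in $J$ is fast, then $P_\nu$ is zero. Otherwise, let $v$ be the
least fast index in $J$, and write $u=u_v$ and $a=a_v$. Note that $y_{v-1}$ is
one of the remaining coordinates, and that every $\psi$ in the range of $P_\nu$
has only slow frequencies in this coordinate.

Let $\sigma\ge0$ be the least integer with
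$2^{\sigma u}|\theta_v|_{\mathbb T}\ge2^{-u-1}$. Since
$|\theta_v|_{\mathbb T}\ge2^{-a-u-1}$, we have
$\sigma\le\lceil a/u\rceil\le256$ and $\sigma u<a+u$. By the minimality of
$\sigma$ (or trivially, if $\sigma=0$), we also have
$2^{\sigma u}|\theta_v|_{\mathbb T}\le1/2$. So $\theta=2^{\sigma u}\theta_v$
satisfies $|\theta|_{\mathbb T}\ge2^{-u-1}$, and summing a geometric series
gives
\begin{equation}
\label{eq:bias}
\Bigl|4^{-u}\sum_{F=0}^{4^u-1}e(\theta F)\Bigr|
\le\frac1{2\cdot4^u|\theta|_{\mathbb T}}\le2^{-u}.
\end{equation}

Now fix all the remaining coordinates other than $y_{v-1}$. In
(\ref{eq:mult}), only the factor with $j=v$ depends on $y_{v-1}$. Thus,
$T_{\nu,\sigma}^*$ multiplies by
\[
\mu(y_{v-1})=\frac1{64}\sum_{i=0}^{63}\alpha_i\,e(\theta F_{v,i}),
\]
where the $\alpha_i$ are constants of modulus 1. The number $q_{v-1}$ is a
power of 2 that is at least $2^{256(u-2)}\ge4^{64u}$. So $\mu$ has period
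$q_{v-1}$, and the 64 fields $F_{v,i}$ are independent and uniform when
$y_{v-1}$ is uniform modulo $q_{v-1}$. Expanding the square and using
(\ref{eq:bias}), we find that the mean of $|\mu|^2$ over a period is at most
\[
\frac1{64}+4^{-u}\le\frac1{49}.
\]
By Lemma~\ref{lem:mass}, the sum of $|\mu\psi|^2$ over $y_{v-1}$ is therefore
at most $1/49$ times the sum of $|\psi|^2$. Summing over the other coordinates
completes the proof.
\end{proof}

Let $E_0$ be the operator that averages over $y_0$. For $j\ge1$, let $E_j$
average over the low $a_j$ bits of $y_j$, keeping $\lfloor y_j/2^{a_j}\rfloor$
and all other coordinates fixed. These are commuting orthogonal projections.
Their product, $E$, averages over all the active segments, and it maps
functions supported on $Q$ to functions supported on $Q$.

\begin{lemma}[Slow Frequency Lemma]
\label{lem:slow}
We have $\|(I-E)P_{\rm slow}\|\le1/100$.
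\end{lemma}
\begin{proof}
Let $\psi$ be in the range of $P_{\rm slow}$. Then $E_0\psi=\psi$. Fix $j\ge1$,
put $L=2^{a_j}$, and let $\tau_h$ be translation of $y_j$ by $h$. For any $L$
numbers, the sum of the squared deviations from their mean is $1/L$ times the
sum of the squared differences over unordered pairs. Hence,
\[
\|\psi-E_j\psi\|^2\le\frac1L\sum_{h=1}^{L-1}\|\tau_h\psi-\psi\|^2 .
\]
If index $j$ is slow and $h<L$, then
$|e(h\theta_j)-1|\le2\pi L/(2q_j)=\pi2^{-u_j}$. So, by Parseval's identity,
$\|\psi-E_j\psi\|\le\pi2^{-u_j}\|\psi\|$. Since the $E_j$ are contractions,
\[
\|\psi-E\psi\|\le\sum_{j=1}^m\|\psi-E_j\psi\|
\le\pi\sum_{u\ge12}2^{-u}\,\|\psi\|\le\frac{\|\psi\|}{100}. \qedhere
\]
\end{proof}

Together, these lemmas give the following.

\begin{lemma}[Active Segment Lemma]
\label{lem:active}
If $\|U\phi-\phi\|\le\Delta$ for every generator $U$ of the layout, then
\[
\|\phi-E\phi\|\le0.3\,\|\phi\|+515\Delta .
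\]
\end{lemma}
\begin{proof}
The operator $E_0=I-P_{\rm top}$ is the average of the rotations, so
$\|P_{\rm top}\phi\|\le\Delta$. Each of the 257 contractions in the product
$T_\nu$ moves $\phi$ by at most $\Delta$, so $\|T_\nu\phi-\phi\|\le257\Delta$.
By Lemma~\ref{lem:fast}, it follows that
$\|P_\nu\phi\|\le\|\phi\|/7+257\Delta$. Therefore, by Lemma~\ref{lem:slow},
\begin{align*}
\|(I-E)\phi\|
&\le\|P_{\rm top}\phi\|+\|P_0\phi\|+\|P_1\phi\|+\|(I-E)P_{\rm slow}\phi\|\\
&\le\Bigl(\frac27+\frac1{100}\Bigr)\|\phi\|+515\Delta. \qedhere
\end{align*}
\end{proof}

We can now finish the argument.

\bigskip\noindent
\textbf{Theorem~\ref{thm:exp}.} \textit{If $S\subseteq[t]$ and $|S|\le t/2$,
then $|\Gamma(S)|\ge(1+2^{-29})|S|$.}

\begin{proof}
We may assume $S$ is nonempty. Let $\phi$ be its indicator function, extended
by zero outside $Q$ in each layout. Let $\Delta$ be the largest value of
$\|U\phi-\phi\|$ over the generators of both layouts, and let $E^{(1)}$ and
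$E^{(2)}$ be the two averaging operators, viewed as acting on functions on
$[t]$. Every segment is active in some layout, so $E^{(1)}E^{(2)}\phi$ is the
constant $|S|/t$. Since $|S|\le t/2$, Lemma~\ref{lem:active} gives
\[
\frac{\|\phi\|}{\sqrt2}\le\|\phi-E^{(1)}E^{(2)}\phi\|
\le\|\phi-E^{(1)}\phi\|+\|\phi-E^{(2)}\phi\|
\le0.6\,\|\phi\|+1030\Delta .
\]
Thus, $\Delta\ge10^{-4}\|\phi\|$. Since $\|U\phi-\phi\|^2=2|U(S)\setminus S|$,
some generator $U$ has
\[
|U(S)\setminus S|\ge 5\cdot10^{-9}|S|\ge2^{-28}|S|.
\]
There are two cases.

\textbf{Case 1:} At least half of $U(S)\setminus S$ lies in $Q$. These points
belong to $\Gamma(S)$, as does $S$ itself, so
$|\Gamma(S)|\ge(1+2^{-29})|S|$.

\textbf{Case 2:} At least half of $U(S)\setminus S$ lies outside $Q$. Then $U$
is a shear, and $|U(S)\cap W|\ge2^{-29}|S|$. The $2^{30}$ spill maps of $U$
have disjoint ranges, and the image of $S$ under each has size $|U(S)\cap W|$.
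So $|\Gamma(S)|\ge2|S|$.
\end{proof}

\end{document}
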